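\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[H\"older continuity and homogeneity]{Quantitative almost reducibility and the sharp threshold for H\"older continuity and homogeneous spectrum of the almost Mathieu operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\beta(\alpha)$ be the exponential rate of rational approximation of the frequency $\alpha$. We prove that the non-critical almost Mathieu operator has homogeneous spectrum and a $1/2$-H\"older integrated density of states if $|\ln|\lambda||>2\beta(\alpha)$. If $|\ln|\lambda||<2\beta(\alpha)$, the spectrum is not homogeneous and the integrated density of states is not H\"older with any exponent. The positive half extends to subcritical analytic potentials and is derived from quantitative almost reducibility.
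\end{abstract}

\maketitle

\section{Introduction}

A one-frequency Schr\"odinger operator acts on $\ell^2(\Z)$ by
\[(H_xu)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n,\]
where $V$ is real-analytic on $\T=\R/\Z$, $\alpha$ is irrational and $x\in\T$. Its spectrum $\Sigma$ does not depend on $x$. If $\mu_x$ is the spectral measure of $\delta_0$, the integrated density of states is $N(E)=\int_\T\mu_x(-\infty,E]\,dx$. We write $L(E)$ for the Lyapunov exponent of the cocycle $(\alpha,S_E)$, where
\[S_E(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix}.\]
The basic example is the almost Mathieu operator, with $V(x)=2\lambda\cos2\pi x$.

This paper concerns two regularity properties. One is H\"older continuity of $N$. The other is \emph{homogeneity} of $\Sigma$ in the sense of Carleson: there is $\mu>0$ such that
\[|\Sigma\cap(E-\epsilon,E+\epsilon)|\ge\mu\epsilon\qquad(E\in\Sigma,\ 0<\epsilon\le\operatorname{diam}\Sigma).\]
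Homogeneity is the standing hypothesis of the inverse spectral theory of Sodin--Yuditskii \cite{SY}. Both properties are sensitive to
\[\beta=\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}\in[0,\infty],\]
where $p_n/q_n$ are the convergents of $\alpha$.

\begin{Problem}
For which $\lambda$ and $\alpha$ is the spectrum of the almost Mathieu operator homogeneous? For which is $N$ H\"older continuous?
\end{Problem}

The first question goes back to Kotani \cite{Ko} and to Damanik--Goldstein--Lukic \cite[Question 3.2]{DGL}; see the account in \cite{LYZZ}. For $|\lambda|=1$ the spectrum has measure zero, and we leave this coupling aside. For $\beta=0$ both properties hold. After the work of Goldstein--Schlag \cite{GS}, the H\"older exponent $1/2$ was obtained by Avila--Jitomirskaya \cite{AJ10} and Avila \cite{A1}. Homogeneity is due to Damanik--Goldstein--Schlag--Voda \cite{DGSV} for strongly Diophantine $\alpha$, and to Leguil--You--Zhao--Zhou \cite{LYZZ} for all $\alpha$ with $\beta=0$.

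For $\beta>0$ there are results at both ends. When $|\ln|\lambda||$ is sufficiently large in terms of $\beta$, H\"older continuity \cite{YZ,LY,HZ} and homogeneity \cite{LS} persist. On the other side, Avila--Last--Shamis--Zhou \cite{ALSZ} found Liouville frequencies for which $N$ is very irregular, and showed that homogeneity fails when $|\ln|\lambda||<c\beta$ for an explicit $c\le1$. To our knowledge, the transition had not been located for either property. We show that both have the same one.

\begin{Theorem}\label{thm-amo}
Consider the almost Mathieu operator with $\alpha$ irrational and $|\lambda|\ne0,1$.
\begin{enumerate}
\item If $|\ln|\lambda||>2\beta$, then $\Sigma$ is homogeneous, and $N$ and $L$ are $1/2$-H\"older continuous.
\item If $|\ln|\lambda||<2\beta$, then $\Sigma$ is not homogeneous, and neither $N$ nor $L$ is H\"older continuous. In fact, with $E_+=\max\Sigma$, there is $K>0$ such that
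\begin{equation}\label{eq-bad}
\limsup_{t\downarrow0}\ |\ln t|^K\big(1-N(E_+-t)\big)=\infty.
\end{equation}
\end{enumerate}
\end{Theorem}

Thus the H\"older exponent does not deteriorate gradually. It is $1/2$ up to the transition, and beyond it no exponent works.

The first half does not depend on the cosine. Call $V$ \emph{$h$-subcritical} if it is holomorphic in $|\Im z|<h$ and the cocycle $(\alpha,S_E(\cdot+iy))$ has zero Lyapunov exponent for all $E\in\Sigma$ and $|y|<h$. For $k\ne0$ let $G_k$ be the gap of $\Sigma$ on which $N\equiv k\alpha\bmod1$, if there is one. Let $G_0$ be the union of the two unbounded gaps.

\begin{Theorem}\label{thm-sub}
Let $V$ be $h$-subcritical with $\pi h>\beta$. There are $C,c>0$ for which the following hold.
\begin{enumerate}
\item For any two distinct gaps with $|j|\le|k|$, we have $|G_k|\le Ce^{-c|k|}\dist(G_k,G_j)$.
\item $\Sigma$ is homogeneous.
\item $\mu_x(E-\epsilon,E+\epsilon)\le C\epsilon^{1/2}$ for all $x\in\T$, $E\in\R$ and $\epsilon>0$. Moreover, $N$ and $L$ are $1/2$-H\"older continuous.
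\end{enumerate}
\end{Theorem}

\begin{Remark}
By Theorem \ref{thm-amo}, the constant $\pi$ is optimal. We do not decide what happens on the line $|\ln|\lambda||=2\beta>0$. The value $2\beta$ also appears in localization at completely resonant phases \cite{Liu}.
\end{Remark}

We now describe the proofs and what they owe to earlier work. The strategy for Theorem \ref{thm-sub} comes from the paper of Huang--Wang--Wang--Zhou \cite{HWWZ} on M\"obius disjointness. They make almost reducibility quantitative for all frequencies, with subexponential conjugacies against exponentially small errors. They use the resonant KAM step of Hou--You \cite{HY}, and they control nearly parabolic constants by tracking the off-diagonal entry and rescaling it with a diagonal matrix. We use these devices to bound $L$ inside the gaps.

Two changes are needed to reach the sharp constant. First, for $\beta>0$ the strips in \cite{HWWZ} shrink to the real line, while we need almost the whole subcritical strip at every denominator. We therefore prove a suitable quantitative form of Avila's almost reducibility theorem \cite{A2,A4} (see also \cite{Ge}). The proof follows the duality route of \cite{AJ10} and uses Lagrange interpolation as in \cite{J}, with a dimension count in place of Green's function estimates. Second, the rescaling must lose nothing. At a denominator $q$, a resonance of order $|m|\le q/2$ leaves a constant term of size $e^{-2\pi h|m|}$ and a nonconstant term of size $e^{-2\pi h(q-|m|)}$. The rescaling replaces both by their geometric mean $e^{-\pi hq}$, whatever $m$ is. This has to be smaller than the next divisor, which is about $e^{-\beta q}$.

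For the negative half we use rational approximation, as in \cite{ALSZ}. A positive approximate solution at the top of the spectrum turns $H_x$ into an operator with the slowly varying potential $\kappa\cos2\pi q_nx$, where $\kappa$ is about $|\lambda|^{q_n}$. Its wells have length about $q_{n+1}$, and they trap states once $\kappa\gg q_{n+1}^{-2}$.

Section \ref{sec-2} collects the background. In Section \ref{sec-3} we state three propositions and deduce the theorems from them. The propositions are proved in Sections \ref{sec-4}, \ref{sec-5} and \ref{sec-6}.

\section{Notations and preliminaries}\label{sec-2}

\subsection{Functions and asymptotics}
Write $e(z)=e^{2\pi iz}$ and $\|x\|_\T=\dist(x,\Z)$. For periodic holomorphic $f$, put
\[\|f\|_r=\sup_{|\Im z|\le r}\|f(z)\|,\qquad |f|_r=\sum_j\|\hat f(j)\|e^{2\pi r|j|}.\]
Both norms are submultiplicative, and $\|f\|_r\le|f|_r\le C(r'-r)\|f\|_{r'}$ for $r<r'$. Let $\bar f(z)=\overline{f(\bar z)}$, entrywise, and put $\operatorname{Re}f=(f+\bar f)/2$ and $\operatorname{Im}f=(f-\bar f)/2i$. We call $f$ \emph{real} if $f=\bar f$.

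We often argue along a sequence of denominators $q\to\infty$. Terms $o(q)$ are then uniform in phases and indices, and \emph{exponentially small} means $O(e^{-cq})$ for some $c>0$. We use the standard bounds
\begin{equation}\label{eq-cf}
|q_n\alpha-p_n|<\frac1{q_{n+1}},\qquad \|j\alpha\|_\T>\frac1{2q_{n+1}}\quad(0<|j|<q_{n+1}).
\end{equation}

\subsection{Cocycles and conjugacies}
For a cocycle $(\alpha,A)$, put $A_n(z)=A(z+(n-1)\alpha)\cdots A(z)$. Suppose that all cocycles in a compact family over $\alpha$ have Lyapunov exponent at most $\ell$. By the uniform subadditive ergodic theorem \cite{Fu} and submultiplicativity, for each $\delta>0$ there is $C$ such that
\begin{equation}\label{eq-unif}
\|A_n\|_0\le Ce^{(\ell+\delta)n}\qquad(n\ge0)
\end{equation}
whenever the frequency is close enough to $\alpha$ and $A$ is close enough to the family.

A \emph{conjugacy} is a real map $W$ with $\det W=1$ and $W(z+1)=\pm W(z)$. It takes $A$ to $W(\cdot+\alpha)^{-1}AW$. In the complex coordinates $(\xi_1\pm i\xi_2)/\sqrt2$, the rotation $R_\theta$ by angle $2\pi\theta$ becomes $\diag(e(\theta),e(-\theta))$. In these coordinates the upper left entry of $W$ has modulus at least $1$ on $\R$, and $\deg W$ is the winding number of its square. Degrees add under products, and $R_{mz/2}$ has degree $m$. Jensen's formula gives
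\begin{equation}\label{eq-deg}
\|W\|_r\ge e^{\pi r|\deg W|}.
\end{equation}

\subsection{Spectral facts}
We refer to \cite{DF} for this subsection. The function $N$ is continuous, the support of $dN$ is $\Sigma$, and every bounded gap is one of the $G_k$. The Thouless formula reads $L(z)=\int\ln|z-E|\,dN(E)$.

If $\rho$ is the fibered rotation number of $(\alpha,S_E)$, then $N(E)=1-2\rho$. A conjugacy of degree $d$ shifts $2\rho$ by $d\alpha$ modulo $1$. Say that a cocycle \emph{preserves a cone} if all its matrices map one fixed proper closed arc of $\R\mathbb P^1$ into itself. Such a cocycle has $2\rho\in\Z$. This gives the following rule.

\begin{Lemma}\label{lem-label}
If $E\in G_k$ and a conjugacy of degree $d$ takes $S_E$ to a cocycle that preserves a cone, then $|k|=|d|$.
\end{Lemma}

Suppose that $L=0$ on $\Sigma$. By Kotani's theorem, for almost every $x$ the function $g_x(z)=\int(E-z)^{-1}d\mu_x(E)$ has purely imaginary boundary values almost everywhere on $\Sigma$. Its exponential Herglotz representation is then Craig's product formula \cite{Cr}:
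\begin{equation}\label{eq-craig}
|g_x(z)|^2=\frac1{|z-E_-||z-E_+|}\prod_{k\ne0}\frac{|z-c_k|^2}{|z-a_k||z-b_k|}\qquad(\Im z>0).
\end{equation}
Here $E_-=\min\Sigma$, the product is over the gaps $G_k=(a_k,b_k)$, and $c_k=c_k(x)\in[a_k,b_k]$.

\subsection{The almost Mathieu operator}\label{sub-amo}
The sign of $\lambda$ does not affect $\Sigma$, $N$ or $L$. For $\lambda>0$, Aubry duality gives
\[\Sigma_\lambda=\lambda\Sigma_{1/\lambda},\qquad N_\lambda(E)=N_{1/\lambda}(E/\lambda),\qquad L_\lambda(E)=\ln\lambda+L_{1/\lambda}(E/\lambda).\]
We have $L=\max\{0,\ln\lambda\}$ on $\Sigma$ \cite{BJ}. For $0<\lambda<1$ the potential is $h$-subcritical with $2\pi h=-\ln\lambda$ \cite[Theorem 19]{A3}. Finally, the union over $x$ of the spectra at frequency $p_n/q_n$ tends to $\Sigma$ in the Hausdorff metric \cite{AMS}.

\section{Proof of the main theorems}\label{sec-3}

\subsection{Three propositions}
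We begin with the form of almost reducibility that we need. The cocycle is allowed to vary along the sequence.

\begin{Proposition}\label{prop-ar}
Let $q\to\infty$ run through a sequence of denominators of $\alpha$. For each term let $A$ be a real $SL(2)$-cocycle, holomorphic in $|\Im z|<h$, and suppose that
\begin{equation}\label{eq-growth}
\max_{0\le n\le2q}\|A_n\|_r\le e^{o(q)}\qquad\text{for every }r<h.
\end{equation}
Fix $r<h$. Along a subsequence, there are conjugacies $W$ with $|\deg W|=o(q)$ and constants $M\in SL(2,\R)$ with $\dist(M,SO(2))\to0$ such that $|W(\cdot+\alpha)^{-1}AW-M|_r$ is exponentially small.
\end{Proposition}

From it we will derive a bound for $L$ in the gaps. This is the only place where the condition $\pi h>\beta$ is used.

\begin{Proposition}\label{prop-height}
Let $V$ be $h$-subcritical with $\pi h>\beta$. There is $\delta>0$ such that, for all large $|k|$,
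\[\sup_{E\in G_k}L(E)\le\frac{e^{-\delta|k|}}{q_{n+1}},\qquad\text{where }q_n\le2|k|<q_{n+1}.\]
\end{Proposition}

The negative result rests on the following positive approximate solution.

\begin{Proposition}\label{prop-ground}
Let $0<\lambda<1$ and $\beta'>0$. Let $p/q$ run through a sequence of convergents with $|q\alpha-p|\le e^{-\beta'q}$. There is $c>0$ such that for large $q$ there are numbers $E_*$ and $\kappa=\lambda^qe^{\pm o(q)}$, and a continuous function $e^{-o(q)}\le\Psi\le e^{o(q)}$ on $\T$, for which
\[\Phi(x):=\frac{\Psi(x+\alpha)+\Psi(x-\alpha)}{\Psi(x)}+2\lambda\cos2\pi x\]
satisfies $|\Phi(x)-E_*-\kappa\cos2\pi qx|\le\kappa e^{-cq}$.
\end{Proposition}

\subsection{Proof of Theorem \ref{thm-sub}}
(1) Let $q_n\le2|k|<q_{n+1}$ and $d=\dist(G_k,G_j)$. By \eqref{eq-cf}, the part of $\Sigma$ between $G_k$ and $G_j$ has $dN$-measure at least $1/(2q_{n+1})$. For $j=0$ we use the nearer component of $G_0$. So for $E\in G_k$,
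\[-L''(E)=\int\frac{dN(E')}{(E-E')^2}\ge\frac1{2q_{n+1}(|G_k|+d)^2}.\]Since $L\ge0$, its value at the midpoint of $G_k$ is at least $|G_k|^2/8$ times the right side. Proposition \ref{prop-height} gives
\[\Big(\frac{|G_k|}{|G_k|+d}\Big)^2\le16e^{-\delta|k|}\]
for large $|k|$. For the finitely many other pairs, $d>0$ because $N$ is continuous. Hence $|G_k|\le\epsilon_kd$ with $\epsilon_k=Ce^{-\delta|k|/2}$.

(2) Choose $k_1$ with $\sum_{|k|>k_1}\epsilon_k\le1/4$. Let $E\in\Sigma$ and $I=(E-\epsilon,E+\epsilon)$. If $\epsilon$ is below a fixed constant, $I$ meets at most one component of $\bigcup_{|k|\le k_1}G_k$. Among the gaps that meet $I$, if there are any, let $G_j$ have the least $|j|$. The set $G_j\cap I$ lies on one side of $E$, so it has length at most $\epsilon$. Any other gap $G_k$ that meets $I$ has $|k|>k_1$, and $|G_k|\le2\epsilon\,\epsilon_k$ by (1). Therefore $|\Sigma\cap I|\ge\epsilon/2$. Larger $\epsilon$ follow by monotonicity.

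(3) Let $z=E+i\epsilon$ and $d_k=\dist(z,G_k)\ge\epsilon$. Since $|z-c_k|\le\max\{|z-a_k|,|z-b_k|\}$, formula \eqref{eq-craig} gives
\[|g_x(z)|^2\le\frac C{d_0}\prod_{k\ne0}\Big(1+\frac{|G_k|}{d_k}\Big).\]
List the gaps as $G_{k_0}=G_0,G_{k_1},\dots$ with $|k_i|$ nondecreasing, and put $D_i=\min_{l\le i}d_{k_l}$. By (1) and the triangle inequality, $|G_{k_i}|\le\epsilon_{k_i}(d_{k_i}+D_{i-1})$. Hence
\[1+\frac{|G_{k_i}|}{d_{k_i}}\le(1+2\epsilon_{k_i})\max\Big\{1,\frac{D_{i-1}}{d_{k_i}}\Big\}=(1+2\epsilon_{k_i})\frac{D_{i-1}}{D_i}.\]
The product telescopes, and we get $|g_x(z)|\le C\epsilon^{-1/2}$. This holds for almost every $x$, and so for every $x$ by continuity.

Now $\mu_x(E-\epsilon,E+\epsilon)\le2\epsilon\,\Im g_x(z)\le C\epsilon^{1/2}$, and averaging over $x$ gives the claim for $N$. By the Thouless formula, $|\nabla L(z)|=|\int g_x(z)\,dx|\le C(\Im z)^{-1/2}$. Integrating along three sides of a square based on $\R$ gives the claim for $L$. \qed

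\subsection{Proof of Theorem \ref{thm-amo}}
By Section \ref{sub-amo} we may assume $0<\lambda<1$. Part (1) is then a case of Theorem \ref{thm-sub}.

For part (2), put $\Lambda=-\ln\lambda$ and fix $\beta'$ with $\Lambda<2\beta'<2\beta$. Apply Proposition \ref{prop-ground} along the convergents with $|q\alpha-p|\le e^{-\beta'q}$. Fix $0<\delta<c$ with $\Lambda+3\delta<2\beta'$. Put
\[E_1=\max\Phi,\qquad\sigma=E_1-E_+,\qquad\nu(t)=1-N(E_+-t).\]
Write $\Psi_n=\Psi(x+n\alpha)$ and $\Phi_n=\Phi(x+n\alpha)$. For finitely supported real $f$, summation by parts gives
\begin{equation}\label{eq-gs}
\langle\Psi f,(E_1-H_x)\Psi f\rangle=\sum_n\Psi_n\Psi_{n+1}(f_{n+1}-f_n)^2+\sum_n(E_1-\Phi_n)\Psi_n^2f_n^2.
\end{equation}
We establish three estimates.

\smallskip
\noindent\textit{The position of the edge.} By \eqref{eq-gs}, $\sigma\ge0$. Take $x=0$ and let $f$ be the tent function of half-width $\ell=\lfloor e^{(\beta'-\delta/2)q}\rfloor$ centered at $0$. On its support $\|qn\alpha\|_\T\le e^{-\delta q/2}$, so $E_1-\Phi_n\le C\kappa e^{-\delta q}$. The first sum in \eqref{eq-gs} is at most $e^{o(q)}\ell^{-2}\|\Psi f\|^2$, and $e^{o(q)}\ell^{-2}\le\kappa e^{-\delta q}$ by the choice of $\delta$. Therefore
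\begin{equation}\label{eq-sigma}
0\le\sigma\le C\kappa e^{-\delta q}.
\end{equation}

\noindent\textit{The density of states.} By \eqref{eq-gs}, the Rayleigh quotient of $E_1-H_x$ at $\Psi f$ is at least $e^{-o(q)}$ times that of the free operator $f\mapsto2f_n-f_{n+1}-f_{n-1}$ at $f$. The min-max principle on large boxes gives
\begin{equation}\label{eq-nu}
\nu(t)\le e^{o(q)}(t+\sigma)^{1/2}\qquad(t>0).
\end{equation}

\noindent\textit{The Lyapunov exponent.} Write a solution of $H_xu=E_1u$ as $u_n=\Psi_nf_n$, and put $y_n=\Psi_n\Psi_{n+1}(f_{n+1}-f_n)$. Then
\[y_n=y_{n-1}+(E_1-\Phi_n)\Psi_n^2f_n,\qquad f_{n+1}=f_n+\frac{y_n}{\Psi_n\Psi_{n+1}}.\]
Start from $f_0=1$ and $y_{-1}=0$. Both sequences are then nonnegative and nondecreasing. When $\cos2\pi q(x+n\alpha)\le0$ we have $E_1-\Phi_n\ge\kappa/2$. For these $n$, with some $a=e^{-o(q)}$,
\[\kappa^{1/2}f_{n+1}+y_n\ge(1+a\kappa^{1/2})(\kappa^{1/2}f_n+y_{n-1}).\]
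These $n$ have density $1/2$. Hence
\begin{equation}\label{eq-Llow}
L(E_1)\ge\tfrac12\ln(1+a\kappa^{1/2})\ge\kappa^{1/2}e^{-o(q)}.
\end{equation}

Since $L(E_+)=0$, the Thouless formula gives
\begin{equation}\label{eq-thou}
L(E_+ +s)=\int\ln\Big(1+\frac st\Big)d\nu(t)=\int_0^\infty\frac{s\,\nu(t)}{t(t+s)}\,dt\qquad(s>0).
\end{equation}
Take $s=\sigma$, which is positive by \eqref{eq-Llow}, and put $t_0=\exp(-e^{\delta q/4})$. By \eqref{eq-sigma} and \eqref{eq-nu}, the range $t\ge t_0$ contributes at most
\[e^{o(q)}\sigma^{1/2}(2+|\ln t_0|)\le\kappa^{1/2}e^{-\delta q/4+o(q)}.\]
Comparing with \eqref{eq-Llow}, we find
\[\int_0^{t_0}\frac{\nu(t)}t\,dt\ge e^{-\Lambda q/2-o(q)}=|\ln t_0|^{-2\Lambda/\delta-o(1)}.\]
This proves \eqref{eq-bad} for any $K>1+2\Lambda/\delta$. Also $L(E_+ +s)\ge\nu(s)\ln2$ by \eqref{eq-thou}, so $L$ is not H\"older at $E_+$.

Finally, suppose that $\Sigma$ is homogeneous. For small $s$, the set $Y=\{t'\in[0,s]:E_+-t'\in\Sigma\}$ has measure at least $\mu s$. Treating $t\le2s$ and $t>2s$ separately, one sees that
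\[\ln(t+s)-\frac1{|Y|}\int_Y\ln|t-t'|\,dt'\le C_\mu\frac s{t+s}\qquad(t\ge0).\]
Integrate against $d\nu(t)$ and use $L=0$ on $\Sigma$. This gives $L(E_+ +s)\le C_\mu sL'(E_+ +s)$. Hence $L(E_+ +s)=O(s^{1/C_\mu})$, a contradiction. \qed

\section{Quantitative almost reducibility: proof of Proposition \ref{prop-ar}}\label{sec-4}

Fix $r<r_1<r_2<h$, and put $a=2\pi r_1$ and $b=2\pi r_2$. Call a sequence of functions \emph{moderate} if $\|f\|_s\le e^{o(q)}$ for each $s<r_1$. Call it \emph{negligible} if, in addition, $\|f\|_0$ is exponentially small. We write $f\approx g$ when $f-g$ is negligible. We use the following facts freely.
\begin{itemize}
\item By the three lines theorem, a negligible sequence is exponentially small on each strip of width $s<r_1$.
\item If $f$ is moderate and $t>0$ is fixed, then $\sup_{|j|\ge tq}|\hat f(j)|$ is exponentially small.
\item A moderate $f$ is negligible as soon as $\sup_j|\hat f(j)|$ is exponentially small.
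\end{itemize}

\subsection{An almost invariant section}

\begin{Lemma}\label{lem-P}
The polynomial
\[P(X)=\prod_{0<|j|<q}\frac{X-e(j\alpha)}{1-e(j\alpha)}=\sum_{n=0}^{2q-2}P_nX^n\]
satisfies $\sum_n|P_n|\le e^{o(q)}$.
\end{Lemma}

\begin{proof}
The function $\ln|1-e(x)|$ has mean zero. Truncating it from below and using uniform equidistribution, we see that the numerator of $P$ is at most $e^{o(q)}$ on the unit circle.

For the denominator, fix a small $\epsilon>0$. By equidistribution, the $j$ with $\|j\alpha\|_\T\ge\epsilon$ contribute at least $-o(q)$ to the logarithm of its modulus. The points $j\alpha$ with $0\le j<q$ are $1/(2q)$-separated by \eqref{eq-cf}. So the other $j$ contribute at least $-Cq\epsilon\ln(1/\epsilon)$. Now let $\epsilon\to0$.
\end{proof}

\begin{Lemma}\label{lem-section}
Along a subsequence, there are $\zeta\in\C$ with $1\le|\zeta|\le e^{o(1)}$, a moderate column $u$ and a moderate row $g$ such that
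\[Au\approx\zeta u(\cdot+\alpha),\qquad gu=1.\]
\end{Lemma}

\begin{proof}
\textit{Step 1: a bounded eigenvector.} On $\ell^\infty(\Z,\C^2)$, define
\[(Uv)(j)=e(-j\alpha)\sum_i\hat A(j-i)v(i).\]
This is the Fourier form of $f\mapsto(Af)(\cdot-\alpha)$. So $U^n$ has kernel $e(-jn\alpha)\widehat{A_n}(j-i)$. By \eqref{eq-growth}, this kernel is bounded by $e^{o(q)-b|j-i|}$ for $n\le2q$. Testing on $v(i)=e(-ix)\xi$ gives $\|U^n\|\ge\|A_n(x)\|\ge1$ for all $n$. Thus the spectral radius of $U$ lies in $[1,e^{o(1)}]$.

A point of the spectrum with maximal modulus is an approximate eigenvalue. The translations $(\tau_kv)(j)=v(j+k)$ satisfy $U\tau_k=e(k\alpha)\tau_kU$. Translate the approximate eigenvectors so that they almost attain their norm at $0$, and take a pointwise limit. We obtain
\[Uv=\zeta v,\qquad|v(0)|=\|v\|_\infty=1,\qquad1\le|\zeta|\le e^{o(1)}.\]

\textit{Step 2: counting peaks.} Call $k$ a \emph{peak} if $|v(j)|\le|v(k)|e^{a|j-k|}$ for all $j$. The point $0$ is a peak. For any $j$, a maximizer of $k\mapsto|v(k)|e^{-a|k-j|}$ is a peak, by the triangle inequality. Hence
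\begin{equation}\label{eq-peak}
|v(j)|\le e^{-a\dist(j,\,\text{peaks})}.
\end{equation}

Fix an integer $K$ with $(b-a)K\ge a+b+1$. Fix $0<t<1/8$ and put $w=\lfloor tq\rfloor$. We claim that, for large $q$, the interval $[-q/4,q/4]$ does not contain $2K+1$ peaks $k_i$ at mutual distances greater than $2w$.

Suppose it does, and put $v_{i,l}=\tau_{k_i+l}v/|v(k_i)|$ for $|l|\le w$. Then
\[Uv_{i,l}=\zeta e((k_i+l)\alpha)v_{i,l},\qquad|v_{i,l}(j)|\le e^{a(|j|+w)},\qquad|v_{i,l}(-l)|=1.\]
There are $(2K+1)(2w+1)>2(2Kw+1)$ of these vectors. So some combination $y=\sum c_{i,l}v_{i,l}$ vanishes on $[-Kw,Kw]$, with $\max|c_{i,l}|=|c_{i_0,l_0}|=1$. Let $\zeta_0$ be the eigenvalue of $v_{i_0,l_0}$. The integers $k_i+l$ are distinct and differ by less than $q$. Therefore
\[P(U/\zeta_0)\,y=c_{i_0,l_0}v_{i_0,l_0}.\]
Evaluate at $-l_0$, and use Lemma \ref{lem-P} and the kernel bound:
\[1\le e^{o(q)}\sum_{|j|>Kw}e^{-b(|j|-w)}e^{a(|j|+w)}\le e^{o(q)-w}.\]
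This is false for large $q$, and the claim follows.

\textit{Step 3: truncation.} Pass to a subsequence along which the sets $\{k/q:k\text{ a peak},\ |k|\le q/4\}$ converge in the Hausdorff metric. By Step 2 the limit has at most $2K$ points. So there is $0<t_0<1/16$ such that every peak has $|k|\le o(q)$ or $|k|\ge3t_0q$. By \eqref{eq-peak}, $|v(j)|\le e^{-a|j|+o(q)}$ for $|j|\le t_0q$. Thus
\[u(z)=\sum_{|j|\le t_0q}v(j)e(jz)\]
is moderate, and so is $Au-\zeta u(\cdot+\alpha)$. Since $Uv=\zeta v$, the Fourier coefficients of the latter at $|j|\le t_0q/2$ are bounded by $e^{o(q)}\sum_{|i|>t_0q}e^{-b|j-i|}$. Hence $Au\approx\zeta u(\cdot+\alpha)$.

\textit{Step 4: a left inverse.} By telescoping and \eqref{eq-growth}, $A_nu\approx\zeta^nu(\cdot+n\alpha)$ uniformly for $0\le n\le2q$. Take a unit row $\xi$ with $\xi v(0)=1$. The row $g_0=\sum_nP_n\zeta^{-n}\xi A_n$ is moderate, and
\[g_0u\approx\sum_nP_n\,\xi u(\cdot+n\alpha)=\sum_{|j|\le t_0q}P(e(j\alpha))\,\xi v(j)\,e(j\,\cdot)=1.\]
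We take $g=g_0/(g_0u)$.
\end{proof}

\subsection{The real conjugacy}
The dichotomy below follows \cite{AJ10,A2}. Put $\Delta=\det(u,\bar u)$. As $A$ is real with determinant one, $\Delta\approx|\zeta|^2\Delta(\cdot+\alpha)$. For $0<|j|<q$ we have $|1-|\zeta|^2e(j\alpha)|\ge1/q$, by \eqref{eq-cf}. Hence $\Delta\approx\hat\Delta(0)$. Along a subsequence, either $|\hat\Delta(0)|\ge e^{-o(q)}$ or $\hat\Delta(0)$ is exponentially small.

\smallskip
\noindent\textit{Case 1: $|\hat\Delta(0)|\ge e^{-o(q)}$.} Then $|\zeta|-1$ is exponentially small. For a suitable sign, the real matrix $(\operatorname{Re}u,\pm\operatorname{Im}u)$ has determinant $\approx|\hat\Delta(0)|/2$. Divide it by the square root of its determinant. We get a moderate conjugacy $W$ such that $W(\cdot+\alpha)^{-1}AW\approx M$ for a rotation $M$.

\smallskip
\noindent\textit{Case 2: $\Delta\approx0$.} For a row $g=(g_1,g_2)$, write $g^\perp=(-g_2,g_1)^T$. Then $\bar u=\chi u+\Delta g^\perp$ with $\chi=g\bar u$, so $\bar u\approx\chi u$. Taking conjugates, and then applying $A$, we get
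\[\chi\bar\chi\approx1,\qquad\chi(\cdot+\alpha)\approx(\zeta/\bar\zeta)\chi.\]
Since $\chi$ is moderate and $\|\chi\|_{L^2}\to1$, there is $j_0=o(q)$ with $|\hat\chi(j_0)|\ge e^{-o(q)}$. So $e(j_0\alpha)-\zeta/\bar\zeta$ is exponentially small. By \eqref{eq-cf}, the same is then true of $\hat\chi(j)$ for $0<|j-j_0|<q$. It follows that $\chi\approx\vartheta^2$, where $\vartheta(z)=e(\theta+j_0z/2)$ for some real $\theta$.

Thus $\vartheta u\approx u_0:=\operatorname{Re}(\vartheta u)$. Also, $\zeta e(-j_0\alpha/2)$ is exponentially close to a real number $\zeta_1$ with $|\zeta_1|=|\zeta|$. Hence $Au_0\approx\zeta_1u_0(\cdot+\alpha)$. The real row $g'=\operatorname{Re}(g/\vartheta)$ satisfies $g'u_0\approx1$, and we normalize it so that $g'u_0=1$. Then $W=(u_0,g'^\perp)$ is a moderate conjugacy, and
\[W(\cdot+\alpha)^{-1}AW\approx\begin{pmatrix}\zeta_1&f\\0&\zeta_1^{-1}\end{pmatrix}\]
with $f$ moderate. Conjugate further by the constant $\diag(e^{\epsilon q},e^{-\epsilon q})$, with $\epsilon>0$ small and fixed. This makes $f$ exponentially small, and it keeps the error exponentially small on a strip of width greater than $r$. It does not change the degree. We take $M=\diag(\zeta_1,\zeta_1^{-1})$.

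\smallskip
In both cases, \eqref{eq-deg} applied to the moderate conjugacy gives $|\deg W|=o(q)$. \qed

\section{Lyapunov exponents in the gaps: proof of Proposition \ref{prop-height}}\label{sec-5}

In the complex coordinates of Section \ref{sec-2}, a real traceless $F$ has the form
\[F=\begin{pmatrix}i\phi&\psi\\\bar\psi&-i\phi\end{pmatrix},\qquad\phi=\bar\phi.\]
The conjugacy $R_{mz/2}$ takes $R_\rho e^F$ to $R_{\rho-m\alpha/2}e^{F'}$, where $F'$ has entries $\phi$ and $e(-mz)\psi$. In this section $C$ denotes absolute constants.

\subsection{Elimination of the non-resonant terms}
The next lemma is a form of \cite[Lemma 3.1]{HY}. It matters here that the smallness condition is linear in $\eta$.

\begin{Lemma}\label{lem-elim}
There is an absolute $\epsilon_0>0$ with the following property. If $0<\eta\le1$ and $|F|_r\le\epsilon\le\epsilon_0\eta$, then a conjugacy of degree zero takes $R_\rho e^F$ to $R_\rho e^{F^*}$, where $|F^*|_r\le C\epsilon$ and the entries of $F^*$ satisfy
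\[\hat\phi(j)=0\ \text{ unless }\|j\alpha\|_\T<\eta,\qquad\hat\psi(j)=0\ \text{ unless }\|j\alpha-2\rho\|_\T<\eta.\]
\end{Lemma}

\begin{proof}
Let $\Pi$ be the projection onto the modes to be removed. The map $Y\mapsto Z=R_\rho^{-1}Y(\cdot+\alpha)R_\rho-Y$ multiplies the modes of the two entries by $e(j\alpha)-1$ and $e(j\alpha-2\rho)-1$. So on the range of $\Pi$ it has an inverse $Z\mapsto Y(Z)$ of norm at most $C/\eta$. Conjugating by $e^Y$ gives
\[F^*=\log(e^{-Y-Z}e^Fe^Y)=F-Z+\mathcal R(Y,Z,F).\]
Here $\mathcal R$ is analytic near $0$, has no linear part, and vanishes when $Z=F=0$. Consequently, in the norm $|\cdot|_r$,
\[|\mathcal R|\le C(|Y|+|Z|+|F|)(|Z|+|F|),\quad|\partial_Y\mathcal R|\le C(|Z|+|F|),\quad|\partial_Z\mathcal R|\le C(|Y|+|Z|+|F|).\]
So $Z\mapsto\Pi(F+\mathcal R(Y(Z),Z,F))$ maps a ball of radius $C\epsilon$ into itself, with Lipschitz constant $O(\epsilon/\eta)$. Its fixed point gives $\Pi F^*=0$.
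\end{proof}

\subsection{Normalization of the constant matrix}
The diagonal rescaling is the one used in \cite{HWWZ}, with the parameter optimized.

\begin{Lemma}\label{lem-norm}
Let $r\ge0$ and $0<b,\epsilon\le1$. Let $A$ be a real cocycle with $|A-M|_r\le\epsilon$, where $M\in SL(2,\R)$ and $\dist(M,SO(2))\le b$. Then the Lyapunov exponent of $A$ is at most $C(b+\epsilon)$. Moreover, after a constant conjugacy, one of the following holds:
\begin{enumerate}
\item[(a)] the cocycle preserves a cone;
\item[(b)] it is within $C(\epsilon+\sqrt{b\epsilon})$ of a constant rotation in the norm $|\cdot|_r$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first claim follows from $\|A\|_0\le1+b+\epsilon$. Put $\eta=\epsilon+\sqrt{b\epsilon}$. After conjugating by a rotation, $M$ has equal diagonal entries, and its upper and lower off-diagonal entries satisfy $|y|\ge|y'|$ and $|y+y'|\le2b$. Let
\[\tau=\min\{|y/y'|^{1/2},\,1+b/\eta\},\]
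where the first term is infinite if $y'=0$. Conjugating by $\diag(\tau^{1/2},\tau^{-1/2})$ replaces $(y,y')$ by $(y/\tau,y'\tau)$. The perturbation becomes at most $\epsilon\tau\le\eta$.

If $\tau=1+b/\eta$, then $|y/\tau+y'\tau|\le2|y+y'|/\tau\le4\eta$, which gives (b). Otherwise the new off-diagonal entries have equal modulus, so the new constant is a rotation or is symmetric. A rotation gives (b). A symmetric constant is conjugate by a rotation to $\pm\diag(e^t,e^{-t})$ with $t\ge0$. If $t$ exceeds a large absolute multiple of $\eta$, the cocycle preserves the cone $|\xi_2|\le|\xi_1|$. If not, we have (b) again.
\end{proof}

In case (b), if $\eta$ is small, the cocycle can be written as $R_\rho e^F$ with $|F|_r\le C\eta$.

\subsection{Proof of Proposition \ref{prop-height}}
Suppose that the proposition fails. Then there is a sequence of labels $|k|\to\infty$ and energies $E\in G_k$ such that
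\begin{equation}\label{eq-contra}
L(E)\ge e^{-o(|k|)}/Q,\qquad q\le2|k|<Q,
\end{equation}
where $p/q=p_n/q_n$ and $Q=q_{n+1}$. We will show that $L(E)\le Ce^{-\delta|k|}/Q$ along a subsequence, for some $\delta>0$. Fix $0<s<r<h$ with $\pi r-2\pi s>\beta$. As $Q\le e^{(\beta+o(1))q}$, we have
\begin{equation}\label{eq-gain}
Q\,e^{-(\pi r-2\pi s)q}\ \text{ is exponentially small.}
\end{equation}

\noindent\textit{Step 1: reduction to a small perturbation of a rotation.}
We have $\dist(E,\Sigma)\le|G_k|\to0$. So \eqref{eq-unif} shows that $S_E$ satisfies \eqref{eq-growth}. Apply Proposition \ref{prop-ar}, and then Lemma \ref{lem-norm} with $b=1$. Case (a) is excluded by Lemma \ref{lem-label}, because $|k|\ge q/2$. Thus a conjugacy of degree $d=o(q)$ takes $S_E$ to $R_\rho e^F$, with $|F|_r\le e^{-cq}$ for some $c>0$.

\smallskip
\noindent\textit{Step 2: getting below the next divisor.}
We claim that, for some $c_1>0$, a conjugacy of degree at most $q$ in modulus takes $S_E$ to $R_{\rho_1}e^{F_1}$ with
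\begin{equation}\label{eq-small}
|F_1|_s\le\epsilon_1:=e^{-c_1q}/Q.
\end{equation}
Step 1 gives this if $Q\le e^{cq/2}$. So assume $Q>e^{cq/2}$, and apply Lemma \ref{lem-elim} with $\eta=1/(8q)$.

If $|j|\le Q/4$ and $q\nmid j$, then $\|j\alpha\|_\T\ge3/(4q)$, because $|\alpha-p/q|<1/(qQ)$. Consider the surviving modes with $|j|\le Q/8$. Those of $\phi$ lie in $q\Z$, and those of $\psi$ lie in a single class $m+q\Z$ with $|m|\le q/2$. We take $m=0$ if $\psi$ has none. Since $Q/8\ge q$, every nonzero mode of $\phi$ has $|j|\ge q$, and every mode $j\ne m$ of $\psi$ has $|j|\ge q-|m|$.

Now conjugate by $R_{mz/2}$, which moves the mode $m$ of $\psi$ to $0$. Recall that $|F^*|_r\to0$. So the resulting cocycle satisfies the hypothesis of Lemma \ref{lem-norm} in the norm $|\cdot|_s$, with
\[b=e^{-2\pi r|m|},\qquad\epsilon=e^{-2\pi r(q-|m|)+2\pi sq}.\]
Indeed, its constant part is a rotation up to $O(|\hat\psi(m)|)$, and for $|j|\ge q-|m|$ we have
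\[e^{2\pi s(|j|+|m|)}\le\epsilon\,e^{2\pi r|j|}.\]
Whatever the value of $m$,
\[\epsilon+\sqrt{b\epsilon}\le2e^{-(\pi r-2\pi s)q}.\]
So in case (b), \eqref{eq-small} follows from \eqref{eq-gain}.

In case (a), Lemma \ref{lem-label} gives $|k|=|d+m|$. Hence $|k|\le q$ and $|m|\ge q/2-o(q)$. Then
\[L(E)\le C(b+\epsilon)\le e^{-(\pi r-2\pi s)q+o(q)}.\]
By \eqref{eq-gain}, this contradicts \eqref{eq-contra}. The claim is proved.

\smallskip
\noindent\textit{Step 3: the remaining resonance.}
By \eqref{eq-small} we may apply Lemma \ref{lem-elim} on the strip of width $s$, with $\eta=1/(4Q)$. By \eqref{eq-cf}, the new $\phi$ has no mode with $0<|j|<Q$. Likewise, the new $\psi$ has at most one mode $m'$ with $|m'|<Q/2$. We take $m'=0$ if it has none. After conjugating by $R_{m'z/2}$, Lemma \ref{lem-norm} applies in the norm $|\cdot|_0$, with
\[b=C\epsilon_1e^{-2\pi s|m'|},\qquad\epsilon=C\epsilon_1e^{-\pi sQ}\le b.\]
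In case (b), since $|k|<Q/2$,
\[L(E)\le C\sqrt{b\epsilon}\le C\epsilon_1e^{-\pi sQ/2}\le Ce^{-\pi s|k|}/Q.\]
In case (a), Lemma \ref{lem-label} gives $|k|\le q+|m'|$, while
\[L(E)\le Cb\le Ce^{-c_1q-2\pi s|m'|}/Q.\]
In both cases $L(E)\le Ce^{-\delta|k|}/Q$ with $\delta=\min\{c_1,\pi s\}$. This contradicts \eqref{eq-contra}. \qed

\section{An approximate ground state: proof of Proposition \ref{prop-ground}}\label{sec-6}

Let $\omega$ denote either $\alpha$ or $p/q$. Let $J_\omega$ be the Jacobi matrix on $\{1,\dots,q-1\}$ with diagonal entries $2\cos2\pi k\omega$ and off-diagonal entries $\lambda$. Note that $\|J_\alpha-J_{p/q}\|\le4\pi e^{-\beta'q}$.

The matrix $J_\omega$ is $\lambda$ times a Dirichlet restriction of the almost Mathieu operator with coupling $1/\lambda$, and Dirichlet determinants are entries of transfer matrices. So Section \ref{sub-amo} and \eqref{eq-unif} give two bounds whenever $\dist(E,\Sigma)\to0$:
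\begin{itemize}
\item the determinant of the restriction of $E-J_\omega$ to any subinterval is at most $e^{o(q)}$ in modulus;
\item the transfer matrices of $(\omega,S_E)$ over at most $q$ steps have norm at most $e^{o(q)}$.
\end{itemize}

\subsection{The periodic problem}
On $\ell^2(\Z/q\Z)$, let
\[(K_xu)_n=u_{n+1}+u_{n-1}+2\lambda\cos2\pi(x+np/q)\,u_n.\]
Let $\mathcal E(x)$ be its top eigenvalue. It is simple, and it has a positive eigenvector $u^x$, which we normalize to have mean $1$. By Section \ref{sub-amo}, $\dist(\mathcal E(x),\Sigma)\to0$ uniformly in $x$.

\begin{Lemma}\label{lem-per}
Uniformly in $x$, we have $\min_nu^x_n\ge e^{-o(q)}$ and $|\mathcal E(x)-\mathcal E(0)|\le4\lambda^q$. Moreover, $\mathcal E(x)-J_{p/q}$ is invertible, with determinant $e^{\pm o(q)}$ and inverse of norm at most $e^{o(q)}$.
\end{Lemma}

\begin{proof}
Write $u=u^x$. Some entry of $u$ is at least $1$, so the transfer matrix bound gives $u_n+u_{n+1}\ge e^{-o(q)}$ for every $n$. Positivity and the eigenvalue equation give $u_{n+1}\le6u_n$. This proves the first claim.

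Use the orthonormal basis $q^{-1/2}e(k(x+np/q))$, $0\le k<q$. In it, $K_x$ is cyclic tridiagonal, with diagonal entries $2\cos2\pi kp/q$, off-diagonal entries $\lambda$, and corner entries $\lambda e(\pm qx)$. Thus its compression to the vectors of mean zero is $J_{p/q}$. We also get Chambers' formula
\[\det(E-K_x)=D(E)-2\lambda^q\cos2\pi qx,\]
where $D$ does not depend on $x$.

In the original basis, $D'(\mathcal E(x))$ is the sum of the principal minors of order $q-1$ of $\mathcal E(x)-K_x$. They are all nonnegative. The minor omitting $n$ is the value at $n+q$ of the solution that equals $0$ at $n$ and $1$ at $n+1$. By reduction of order, it equals
\[u_n^2\sum_{i=n}^{n+q-1}\frac1{u_iu_{i+1}}.\]
This is at least $1$ when $u_n$ is maximal. So $D'\ge1$ on the interval $\mathcal E(\T)$, and Chambers' formula gives the second claim.

The adjugate of $\mathcal E(x)-K_x$ is $D'(\mathcal E(x))$ times the orthogonal projection onto $u$. Therefore
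\[\det(\mathcal E(x)-J_{p/q})=D'(\mathcal E(x))\,\frac{(\sum_nu_n)^2}{q\sum_nu_n^2}\ge\frac1q.\]
The remaining claims follow from the determinant bound and Cramer's rule.
\end{proof}

\subsection{Passing to the irrational frequency}
Put $c_0=\frac12\min\{-\ln\lambda,\beta'\}$ and $I=\{E\in\R:|E-\mathcal E(0)|\le e^{-c_0q}\}$. By Lemma \ref{lem-per} and a Neumann series, for $E\in I$ and both values of $\omega$,
\begin{equation}\label{eq-res}
\|(E-J_\omega)^{-1}\|\le e^{o(q)},\qquad\det(E-J_\omega)=e^{\pm o(q)}.
\end{equation}
Define $\varphi=\lambda(E-J_\omega)^{-1}\delta_1$ on $\{1,\dots,q-1\}$, and extend it by $\varphi(0)=1$ and $\varphi(-k)=\varphi(k)$. Put
\[\psi_{E,\omega}(x)=\sum_{|k|<q}\varphi(k)e(kx).\]
Comparing Fourier coefficients, we see that $\psi=\psi_{E,\omega}$ satisfies the exact identity
\begin{equation}\label{eq-exact}
\psi(x+\omega)+\psi(x-\omega)+(2\lambda\cos2\pi x-E)\psi(x)=m_\omega(E)+\gamma_\omega(E)\cos2\pi qx,
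\end{equation}
where
\[m_\omega(E)=2+2\lambda\varphi(1)-E,\qquad\gamma_\omega(E)=2\lambda\varphi(q-1)=\frac{2\lambda^q}{\det(E-J_\omega)}.\]
By \eqref{eq-res}, the functions $\psi_{E,\omega}$, $m_\omega$ and $\ln(\gamma_\omega/\lambda^q)$ are bounded by $e^{o(q)}$ on $I$, together with their first two derivatives in $E$. Changing $\omega$ from $p/q$ to $\alpha$ changes $\psi_{E,\omega}$ and $m_\omega$ by at most $e^{-\beta'q+o(q)}$. Also
\[m_\omega'(E)=-1-2\|(\varphi(k))_{0<k<q}\|^2\le-1.\]

First take $\omega=p/q$ and $E=\mathcal E(x)$. The vector $(\psi(x+np/q))_n$ has mean $1$, and by \eqref{eq-exact} the matrix $K_x-E$ maps it to a constant vector. So its difference with $u^x$ lies in the kernel of $J_{p/q}-E$, and is therefore zero. This has two consequences.
\begin{itemize}
\item $\psi_{\mathcal E(x),p/q}(x)=u^x_0\ge e^{-o(q)}$. Hence $\psi_{E,\alpha}(x)\ge e^{-o(q)}$ for all $E\in I$ and all $x$.
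\item $m_{p/q}(\mathcal E(0))=-\gamma_{p/q}(\mathcal E(0))$. Hence $|m_\alpha(\mathcal E(0))|\le e^{-2c_0q+o(q)}$, and $m_\alpha$ has a zero $E_*$ within that distance of $\mathcal E(0)$.
\end{itemize}

Now define
\[\kappa=\frac{\gamma_\alpha(E_*)}{|m_\alpha'(E_*)|}=\lambda^qe^{\pm o(q)},\qquad E(x)=E_*+\kappa\cos2\pi qx\in I,\qquad\Psi(x)=\psi_{E(x),\alpha}(x).\]
Then $e^{-o(q)}\le\Psi\le e^{o(q)}$. By Taylor's formula and the choice of $\kappa$, the right side of \eqref{eq-exact} at $\omega=\alpha$ and $E=E(x)$ is $O(\kappa^2e^{o(q)})$. Moreover, $|E(x\pm\alpha)-E(x)|\le2\pi\kappa e^{-\beta'q}$. So replacing $\psi_{E(x),\alpha}(x\pm\alpha)$ by $\Psi(x\pm\alpha)$ costs at most $\kappa e^{-\beta'q+o(q)}$. Dividing by $\Psi(x)$, we obtain
\[|\Phi(x)-E(x)|\le\kappa e^{-2c_0q+o(q)}.\]
The proposition follows with $c=c_0$. \qed

\end{document}
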